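# Perfectly invisible isotropic inclusions in electrical impedance tomography in dimensions four and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shape reconstruction methods for electrical impedance tomography assume that the conductivity contrast has a sign or some regularity. We show that without such an assumption even the presence of an inclusion cannot be detected. In every dimension $n\ge4$, any open set can be filled with a bounded, uniformly positive scalar conductivity that differs from $1$ almost everywhere and has exactly the Neumann-to-Dirichlet map of the constant conductivity $1$. Thus uniqueness in Calderón's problem fails already at the constants. The conductivity is an assemblage of disjoint balls carrying finitely many explicit radial profiles. The three-dimensional case is not settled.

## 1 Introduction

*Electrical impedance tomography* (EIT) probes a body $\Omega\subset\mathbb R^n$ with boundary currents. The potential solves
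$$\nabla\cdot(\gamma\nabla u)=0\quad\text{in }\Omega,$$
and the ideal measurements form the *Neumann-to-Dirichlet map* $\Lambda(\gamma)$. Calderón [4] asked whether $\Lambda(\gamma)$ determines a bounded, uniformly positive scalar conductivity $\gamma$. It does in simply connected planar domains [2]. For $n\ge3$ it does among smooth [22], Lipschitz [6] and $W^{1,2}$ conductivities [7]. Pairs of bounded measurable conductivities with equal data were recently found for $n=3$ in [20] and for all $n\geq 3$ in [7]; see also [24]. The examples in [7, 20] compare one rough conductivity with another.

In practice one often asks only where $\gamma$ differs from a known background. The *monotonicity method* [23] answers this by semidefiniteness tests. Harrach and Ullrich [16] proved that the tests give the outer shape of the inclusion when the contrast is definite or piecewise analytic. Garde and Staboulis [11] proved that regularized tests, applied to noisy electrode data, converge to the ideal ones.

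In this paper we ask whether any method can work for a general bounded contrast, and in particular whether a nonconstant $\gamma$ can satisfy $\Lambda(\gamma)=\Lambda(1)$. The known invisible structures are anisotropic [14], or are invisible to finitely many fields or electrodes [1, 8, 17]. Local rigidity results [18, 19] point towards uniqueness.

Our main result (Theorem 1) is that perfectly invisible bounded isotropic inclusions exist for all $n\ge4$, and that they can have any shape. For the proof we enlarge the class of media by weak nonlocal perturbations of short range, called *circuits*. We show that a region containing a circuit can be replaced, with no change in the boundary data, by a true conductivity on a fixed fraction of its volume and a new circuit on the rest. The new circuit obeys the same bounds as the old one. We start from the empty circuit and iterate.

Several ingredients are known. The radial profiles come from Bargmann potentials [3]; see [9, 12] for explicit examples of this kind. Filling a region with balls goes back to Hashin and Shtrikman [17]. That thin, highly conducting fibres produce nonlocal forms is a central idea of Camar-Eddine and Seppecher [5]. We also use duality as in quantitative Runge approximation [21], separated expansions as in the fast multipole method [13], and an argument of Domar [10]. The new part is the exact scheme that combines them.

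Two limitations should be stated. The contrast is finite, but we do not estimate it. The proof also does not cover $n=3$, where the estimate for thin wires fails by a logarithm (Remark 1).

Section 2 states the theorem and reduces it to two propositions. Section 3 develops the operations on circuits, and Section 4 proves the first proposition. Section 5 constructs the physical components, and Section 6 proves the second proposition. Three technical lemmas are in Appendix A.

## 2 Invisible inclusions

### 2.1 Continuum model and main result

Throughout, $n\ge4$, $\nu=(n-2)/2$ and $\kappa=\nu+\frac12$. For $p>0$, $p\ne\nu+\kappa$, define on the unit ball
$$\gamma_p(x)=p^{-2}\big(\nu-\sigma(\log|x|)\big)^2,\qquad \sigma'=\kappa^2-\sigma^2,\quad\sigma(0)=\nu-p. \tag{1}$$
On $(-\infty,0]$ the function $\sigma$ is strictly monotone, with limit $-\kappa$ at $-\infty$. Hence $\gamma_p$ is bounded and uniformly positive, and it equals $1$ only on the unit sphere.

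**Theorem 1.** *Let $n\ge4$. There is $K=K(n)$ with the following property. Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain, let $D\subseteq\Omega$ be open, and let $\gamma_0$ be a bounded, uniformly positive conductivity equal to $1$ on $D$. Then there is a scalar conductivity $\gamma$ such that*
$$\gamma=\gamma_0\ \text{ outside }D,\qquad K^{-1}\le\gamma\le K\ \text{ and }\ \gamma\neq1\ \text{ a.e. in }D,\qquad\Lambda(\gamma)=\Lambda(\gamma_0).$$
*Up to a null set, $D$ is a disjoint union of balls on each of which $\gamma$ is a rescaled copy of one of finitely many profiles* (1).

**Corollary 1.** *For $n\ge4$ and $\gamma_0=1$, the conductivity of Theorem 1 has the same complete electrode model data as the constant $1$, for all electrodes and contact impedances. No ball $B\subseteq\Omega$ passes the monotonicity test $\Lambda(1+a\chi_B)-\Lambda(\gamma)\ge0$ with $a>0$.*

*Proof.* The variational problem for the electrode model depends on $\gamma$ only through the Dirichlet-to-Neumann form. The operator $\Lambda(1+a\chi_B)-\Lambda(1)$ is negative semidefinite and nonzero. ∎

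### 2.2 Circuits

All forms are real and symmetric, and $q(u)=q(u,u)$. We write $\mathcal E(u)=\int|\nabla u|^2$ and $B_r=B(0,r)$. A *form on $V$* is a bounded form in $\nabla u|_V\in L^2$. Its norm and singular values refer to that space. Put
$$\beta_0=n-\tfrac32,\qquad\beta_1=n-\tfrac{11}8,\qquad\beta=n-\tfrac54 .$$

We consider forms on $H^1(\Omega)\oplus\mathcal X$, where $\mathcal X$ is a Hilbert space of *hidden variables*. The *Cauchy data* of such a form $q$ are the boundary values and fluxes of the pairs $(u,\xi)$ that are $q$-orthogonal to $H^1_0\oplus\mathcal X$. Two forms are *equivalent* if their Cauchy data agree. Invertible substitutions that fix the trace of $u$ preserve Cauchy data. So does the elimination of hidden variables whose diagonal block is invertible.

Let $U$ be bounded and open. A *scale function* is an $\varepsilon_0$-Lipschitz function $h$ on $U$ with $0<h\le\varepsilon_0\operatorname{dist}(\cdot,\partial U)$. The small constant $\varepsilon_0(n)$ is fixed in Section 4. Choose a maximal set of points $x$ for which the balls $B(x,h(x)/3)$ are disjoint. The *cells* $B(x,h(x))$ cover $U$ with bounded overlap. Two cells are *adjacent* if they meet.

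Give each cell $Q$ a Hilbert space $\mathcal X_Q$ and a self-adjoint involution $J_Q$. We use two kinds of functionals:

- a *hidden functional* at $Q$ is $\xi\mapsto\langle\xi_Q,e\rangle$ with $\|e\|\le1$;
- a *field functional* at $Q$ is $u\mapsto\int_QF\cdot\nabla u$ with $\|F\|_{L^2}\le1$.

A *link* of *level* $t$, or *weight* $e^{-t}$, is a term $2e^{-t}\ell f$, where $\ell$ is a hidden functional at $Q$. It is a *tap* if $f$ is a field functional at $Q$. It is a *hop* if $f$ is a hidden functional at $Q$ or at an adjacent cell.

**Definition 1.** A *circuit* in $U$ is a form
$$b(u,\xi)=\sum_Q\langle J_Q\xi_Q,\xi_Q\rangle+\text{a sum of taps and hops}.$$
Given $A\ge1$ and $t_0$, it is *admissible* if the following holds at each cell. There are at most $t^\beta$ hops of level $\le t$ and at most $t^\beta$ taps of level $\le At$, and there are none when $t<t_0$.

It is *$t_*$-weak* if at each cell there are at most $t^{\beta_1}$ links of level $\le t$, and none when $t<t_*$.

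For large $t_*$ a $t_*$-weak circuit is admissible. We always take $t_0$ large, so the weights at a cell have a small sum. Eliminating the hidden variables then turns an admissible circuit into a form $B$ with
$$|B(u)|\le\tfrac12\int_U|\nabla u|^2 . \tag{2}$$

### 2.3 Proof of the main result

Let $N(E;t)$ be the number of singular values of $E$ exceeding $e^{-t}$. Bounds on $N$ are understood for $t\ge2$.

**Proposition 1 (splitting).** *There are positive constants $d<1$, $A$, $C_0$, $c_0$, depending only on $n$, with the following property. Let $\varepsilon>0$, let $t_0$ be sufficiently large, and let $b$ be an admissible circuit in $U$. Then $\mathcal E+b$ is equivalent to $\mathcal E+\sum_aE_a+b'$, where*

1. *$\{B^a\}$ is a locally finite family of disjoint closed balls in $U$, of total measure at least $c_0|U|$;*
2. *$E_a$ is a form on the concentric ball $(1-d^2)B^a$, with $\|E_a\|\le\varepsilon$ and $N(E_a;t)\le C_0t^\beta$;*
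3. *$b'$ is an admissible circuit in $U\setminus\bigcup B^a$.*

*The substitutions used change $u$ only in $U$.*

**Proposition 2 (realization).** *For each $\delta_0\in(0,\frac12)$ there is $\varepsilon>0$ with the following property. Given $C_0$, $A$ and $t_0$, there is a finite set of profiles* (1) *such that, for every form $E$ on $B_{1-\delta_0}$ with $\|E\|\le\varepsilon$ and $N(E;t)\le C_0t^\beta$, the form $\mathcal E+E$ is equivalent on $B_{1+\delta_0}$ to*
$$\int\gamma|\nabla u|^2+b .$$
*Here $\gamma$ is a rescaled profile from this set on each of finitely many disjoint balls, one of which is $B_1$, and $\gamma=1$ elsewhere. The circuit $b$ is admissible and lives in an open set of full measure in the complement of these balls.*

*Proof of Theorem 1.* Take $d,A,C_0$ from Proposition 1 and put $\delta_0=d^2/2$. Take $\varepsilon$ from Proposition 2, and then fix $t_0$. Start with $\gamma_0$ and the empty circuit in $U_0=D$.

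Suppose that $\gamma^{(k)}=1$ on $U_k$, and that $\gamma^{(k)}$ together with an admissible circuit in $U_k$ is equivalent to $\gamma_0$. Apply Proposition 1, and then a rescaled Proposition 2 in every $B^a$. By (2) the resulting forms are uniformly coercive. Minimizing with fixed traces on the spheres $\partial B^a$ shows that all the replacements can be made at once.

We obtain $\gamma^{(k+1)}$ and an admissible circuit in $U_{k+1}\subset U_k$, with $|U_{k+1}|\le(1-2^{-n}c_0)|U_k|$. The conductivity changes only on balls that fill $U_k\setminus U_{k+1}$ up to a null set, and it never changes there again. Hence $\gamma^{(k)}$ converges almost everywhere to a conductivity $\gamma$ of the stated type.

By (2), the Dirichlet-to-Neumann form of $\gamma_0$ lies between those of $\gamma^{(k)}\pm\frac12\chi_{U_k}$. Both sequences are uniformly elliptic and converge to $\gamma$ almost everywhere, so both forms converge to that of $\gamma$. ∎

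## 3 Operations on circuits

### 3.1 Local operations

In intermediate steps we allow the cells to be replaced by other *sites*. A site carries a hidden space and has its taps in a neighbourhood, and each neighbourhood meets boundedly many others.

**Lemma 1.** *The following operations give equivalent forms.*

*(a) Copying. Let a hidden functional $\ell$ sit at the root of a tree of bounded degree, whose vertices are placed at sites and whose edges are assigned large levels. Add one hop of the assigned level for each edge. In any link, $\ell$ may then be replaced by a hidden functional at a vertex $v$. The level of that link drops by the sum of the levels between the root and $v$.*

*(b) Products. For field functionals $f,g$, the term $2e^{-2t}fg$ may be replaced by two taps of level $t$, and $\pm e^{-2t}f^2$ by one.*

*(c) Sweeping. Let $q$ be $\mathcal E$, or a perturbation of norm at most $\frac12$, on a ball $V$, and let $\omega\ge0$ be bounded. Suppose that $|\int F\cdot\nabla v|\le\|\omega\nabla v\|_{L^2(V)}$ for all $q$-harmonic $v$. Then*
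$$\int_V F\cdot\nabla u=\int_V F'\cdot\nabla u+q(\varphi,u),\qquad\|F'/\omega\|_{L^2}\le1, \tag{3}$$
*with $\varphi\in H^1_0(V)$ and $\|\nabla\varphi\|\le2\|F-F'\|$. In any family of taps, $F$ may be replaced by $F'$. Each swept tap of level $\tau$ then creates one product of hidden functionals for each nearby site. Its weight is at most $Cme^{-\tau}\|\nabla\varphi\|$, where $m$ bounds the local sums of $e^{-\tau}(\|F'\|+\|\nabla\varphi\|)$ over all taps.*

*Proof.* (a) At each vertex other than the root introduce scalars $\mu_v,\xi_v$. Add $2\mu_v(\xi_v-e^{-t_v}\xi_{v^-})$, where $v^-$ is the parent, $t_v$ is the level of the edge, and $\xi_{\rm root}=\ell$. The multipliers force $\xi_v=e^{-\sum t}\ell$, and they are uniquely determined because the weights are small.

(b) Eliminate $\xi,\xi'$ from $-2\xi\xi'+2e^{-t}(\xi f+\xi'g)$, or $\xi$ from $\mp\xi^2+2e^{-t}\xi f$.

(c) The Hahn–Banach theorem gives $F'$ such that $F-F'$ annihilates the gradients of $q$-harmonic functions. Solving a Dirichlet problem gives $\varphi$. The sum of all taps now reads $2(\mathbf F'\xi,\nabla u)+2q(\Phi\xi,u)$. The substitution $u\to u-\Phi\xi$ removes the second term and adds $-q(\Phi\xi)-2(\mathbf F'\xi,\nabla\Phi\xi)$. Expand one factor $\Phi\xi$ over the swept taps. ∎

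A *flat term* of level $\tau$ and scale $r$ is an expression
$$\ell\sum_Q e^{-\tau-c2^{k(Q)/2}}f_Q .$$
Here $\ell$ is a hidden functional at a root cell of size $\asymp r$. The cells $Q$ lie within $Cr$ of the root and have size $\asymp2^{-k(Q)}r$, and $f_Q$ is a hidden or field functional at $Q$. We require that each cell in this region be joined, by a chain of bounded length, to the root or to a cell twice as large.

**Lemma 2.** *Suppose that near each point and at each dyadic scale there are at most $C\tau^b$ flat terms of level $\le\tau$, and that all levels are large. Their sum is equivalent to a circuit with at most $C't^b(\log t)^{C'}$ links of level $\le t$ at each cell. Its least level tends to infinity with the least level of the flat terms.*

*Proof.* For each term, the chains form a tree with boundedly many vertices in each cell. Copy $\ell$ along it, with edge level $\max\{c'\tau/\log^2\tau,\,e^{\sqrt k}\}$ at depth $k$.

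Distinguish the cases $k\le\log^2\tau$ and $\tau<e^{\sqrt k}$. For small $c'$, the levels on a path to depth $k$ add up to at most $\tau/2+C(k+1)e^{\sqrt k}$. The link with $f_Q$ therefore keeps level at least $\tau/2+e^{\sqrt k}-C$. Thus every link of level $\le t$ has $\tau\le Ct\log^2t$ and $k\le C\log^2t$. ∎

### 3.2 Correction by an enclosing shell

Consider a medium that is homogeneous outside a compact subset of $B_r$ and has a nonnegative Dirichlet-to-Neumann form annihilating constants. Let $\mathcal H_r$ be the harmonic functions on $B_r$ modulo constants, with the Dirichlet norm. Write the Dirichlet-to-Neumann form as $1+E_r$ on $\mathcal H_r$.

For $v\in\mathcal H_r$, let $u_v$ be the solution with incident field $v$ and decaying scattered field. The *response* of the medium is
$$T(v,v')=\int_{\partial B_r}(v'\partial_ru_v-u_v\partial_rv').$$
It is compatible with restriction from larger balls. Separation of variables gives
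$$T=E_r(1+GE_r)^{-1},\qquad E_r=T(1-GT)^{-1}, \tag{4}$$
where $G$ multiplies harmonics of degree $l$ by $l/(2l+n-2)\le\frac12$. If two coercive forms differ by $B$, their responses differ by $B(u_v,\tilde u_{v'})$, where the solutions belong to the two forms.

We call $T$ *thin* if $N(T;t)\le Ct^{n-1}(\log t)^{-2}$. We call it *$\varepsilon$-negligible* if $\|T\|\le\varepsilon$ and $N(T;t)\le t^{n-1}(\log t)^{-7/4}$. A uniformly thin family that tends to zero in norm is eventually $\varepsilon$-negligible.

**Lemma 3.** *Given $r_1<r_2$ and $t_*$, there is $\varepsilon_*>0$ with the following property. Let $T_0$ be the response of a medium on $\mathcal H_{r_1}$. Let $\|T_1\|\le\frac12$, and let $T_1-T_0$ be a sum of five $\varepsilon_*$-negligible forms. Then a $t_*$-weak circuit in $r_1<|x|<r_2$ changes the response to $T_1$.*

*This circuit is a sum of finite circuits. The $j$th is equivalent to a rank-one form of norm at most $Cs_j$, where $s_j$ are the singular values of $T_1-T_0$.*

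*Proof.* Write $T_1-T_0=\sum_j\Delta_j$ with $\Delta_j$ of rank one and norm $s_j$. Put $j$ in band $k$ if $e^{-2^{k+1}}<s_j\le e^{-2^k}$. Band $k$ has $R_k\le C2^{k(n-1)}k^{-7/4}$ members, and only large $k$ occur when $\varepsilon_*$ is small. Choose decreasing radii $\varrho_j$ in a compact subinterval of $(r_1,r_2)$, with band $k$ evenly spaced in an interval of length $ck^{-5/4}$.

Let $T^j=T_0+\sum_{i\ge j}\Delta_i$. Let $B_j$ be the difference of the forms $E_{\varrho_j}$ that (4) assigns to $T^j$ and $T^{j+1}$. It has rank one and norm at most $Cs_j$. Placed on the traces on $|x|=\varrho_j$, it changes the response from $T^{j+1}$ to $T^j$. The medium inside that sphere has response $T^{j+1}+o(1)$ as $j\to\infty$, and the outer spheres amplify this error by at most $C\prod(1+Cs_i)$. Hence $\sum B_j$ produces $T_1$.

It remains to route these forms. Put $\tau_k=k^{1/\beta_0}$, and choose a scale function comparable to $h_k=C_1\tau_k2^{-k}$ on band $k$. By the trace inequality and Lemma 1(b), $B_j$ is a single tap of level at least $2^{k-1}-Ck$, supported within $h_k$ of its sphere.

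On this sphere take $2^{-i}$-nets for $1\ge2^{-i}\ge h_k$, and join each point by a geodesic to a nearest point of the preceding net, starting from one root. Rotate the resulting tree at random, independently for each $j$. Replace its arcs by chains of cells, and give generation $i$ the edge level $t_i=\tau_k2^{i(n-2)/\beta_0}$. The levels along a branch add up to at most
$$C\sum_i2^{-i}t_i/h_k\le C\tau_k/h_k\le2^{k-2}$$
if $C_1$ is large. By Lemma 1(a) we obtain taps of level at least $2^k/5$. A cell is near at most $C(1+R_kh_kk^{5/4})\le C2^{k\beta_0}$ spheres, which bounds the number of its taps.

Each nearby sphere contributes boundedly many hops of generation $i$ to a given cell, and it does so with probability at most $C(2^ih_k)^{n-2}$. The expected number is therefore at most
$$C+C\tau_k^{n-1}k^{-1/2}2^{i(n-2)}\le Ct_i^{\beta_0}.$$
Since $t_i^{\beta_0}\ge k$, Chernoff's inequality bounds the probability of exceeding $C't_i^{\beta_0}$ by $e^{-C''k}$, with $C''$ as large as we wish. There are at most $C^k$ cells and generations in the band, so some choice of rotations gives the bound for all of them.

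Summing over $i$, each cell has at most $Ct^{\beta_0}$ links of level $\le t$. The least level tends to infinity as $\varepsilon_*\to0$. ∎

## 4 Splitting a circuit

This section proves Proposition 1. Put
$$A=d^{-1}\sqrt{\log(1/d)},\qquad X=At_0 .$$
Constants $c,C$ do not depend on $d$ or $t_0$. We choose $d$ small and then $t_0$ large. Lengths are measured in units of the local value of $h$.

The point is that a signal of level $t$ can cross a gap of width $d^2$ between two balls with a leak of level $ct\,d^{-1}\log(1/d)$, whereas a chain of cells needs only $C/d$ steps to reach into the gap.

**Step 1: a network of balls.** Move the centres of the cells by at most $h/10$, one after another, so that each stays at distance $c$ from the affine span of any three or fewer earlier centres nearby. The segments joining the centres of adjacent cells are then uniformly separated, except at common endpoints, where their angles are bounded below.

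Put a ball of small fixed radius, a *hub*, at each centre. Along the rest of each segment put a chain of $N$ equal tangent balls, with $N$ large and fixed. Call all these balls $\hat B^a$. Any two are either consecutive and tangent, or at distance at least $c$. Let $B^a=(1-d^2)\hat B^a$ and $B^a_-=(1-d^2)B^a$. Assertion 1 holds. Attach each $\mathcal X_Q$ to its hub.

Let $V\supset Q$ be the ball of radius $2$ concentric with the hub. Fix $r$ so that $rV$ lies in the inner half of the hub. The constant $r$ does not depend on $\varepsilon_0$, and we fix $\varepsilon_0\ll r^4$. Expansion in homogeneous harmonic polynomials and the inequality $1\le y+y^{-4}$ give, for harmonic $v$,
$$\|\nabla v\|^2_{L^2(V)}\le e^{X}\|\nabla v\|^2_{L^2(rV)}+e^{-4X}\|\nabla v\|^2_{L^2(r^{-4}V)} .$$
Sweep all taps accordingly. A tap of level $\tau\geq X$ becomes

- a tap in $rV$, of level at least $\tau/3$;
- a *residual* tap in $r^{-4}V$, of level at least $\tau+2X$;
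- boundedly many products of hidden functionals at nearby hubs, of level at least $\tau/2$.

Copy along the chains of balls to carry these products and the original hops. Now every hop lies in one ball or joins two tangent balls. Each ball has at most $Ct^\beta$ hops of level $\le t$, and none of level below $ct_0$.

**Step 2: sending the hops through the gaps.** Let $\hat B^a$ and $\hat B^b$ be tangent. Let $z_a,z_b$ be the two points that are inverse with respect to both $\partial B^a_-$ and $\partial B^b_-$. They lie within $Cd$ of the contact point.

Use bispherical coordinates $(s,\omega)\in\mathbb R\times S^{n-1}$, with $s=\log(|x-z_b|/|x-z_a|)$. The polar angle of $\omega$ is the angle $z_axz_b$. The two spheres are $s=s_a$ and $s=s_b$, with $s_a-s_b\asymp d$. For a normalized spherical harmonic $Y$ of degree $l$, put $\lambda=l+\nu$ and
$$\varphi_a=(2\lambda)^{-1/2}|\nabla s|^{\nu}e^{-\lambda|s-s_a|}Y(\omega),$$
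and define $\varphi_b$ in the same way. These are single layer potentials on the two spheres. Conformal invariance gives
$$\mathcal E(\varphi_a)=\mathcal E(\varphi_b)=1,\qquad\mathcal E(\varphi_a,\varphi_b)=e^{-\lambda(s_a-s_b)},$$
and orthogonal harmonics give orthogonal potentials.

We use only separated harmonics whose degree on the equatorial sphere $S^{n-2}$ is at least $l/2$. There are at least $cL^{n-1}$ of them with $L\le l\le2L$, and they vanish to order $l/2$ at the pole. In particular $\varphi_a$ has no net charge, so $\mathcal E(\cdot,\varphi_a)$ is a bounded multiple of a field functional on $B^a_-$.

Let $\chi$ be a cutoff equal to $1$ within a small fixed distance of the contact point. Its support meets no third ball, no inner half of a hub, and no other such support. Where $\chi\ne1$ the polar angle is at most $Cd$. Hence, for small $d$ and large $l$,
$$\|\nabla((1-\chi)\varphi_a)\|\le C^l(Cd)^{l/2-1}\le d^{l/3}, \tag{5}$$
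and the same holds for $\varphi_b$.

Take the hops $2e^{-t}\ell_a\ell_b$ across this contact in increasing order of level. Assign them orthogonal harmonics of degrees $l\asymp t/d$, with $\lambda(s_a-s_b)\le t/2$. There are enough harmonics because $\beta<n-1$. Put
$$\mu^2=e^{-t+\lambda(s_a-s_b)}\le e^{-t/2},\qquad\Psi\xi=\sum\mu\,(\ell_a\varphi_a-\ell_b\varphi_b).$$
At all contacts substitute $u\to u+\chi\Psi\xi$. Since
$$\mathcal E(\Psi\xi)=\sum\mu^2(\ell_a^2+\ell_b^2)-\sum2e^{-t}\ell_a\ell_b,$$
the hops across the contact cancel. The taps in the inner halves of the hubs do not change. The form becomes
$$\mathcal E(u)+\sum_a\big(\langle C_a\xi_a,\xi_a\rangle+2\langle\xi_a,F_au\rangle\big)+R(u,\xi).$$
Here $C_a$ is close to an involution. The operator $F_a$ acts on $\nabla u|_{B^a_-}$, with $\|F_a\|\le e^{-ct_0}$ and $N(F_a;t)\le Ct^\beta$.

The remainder $R$ consists of the residual taps, their values on $\chi\Psi\xi$, and the cutoff errors. By (5), a hop of level $t$ causes boundedly many errors, of level at least $cAt\sqrt{\log(1/d)}$. For small $d$, all links of $R$ therefore have bounded range and level at least $3X$. Locally at most $C(\tau/A)^\beta$ of them have level $\le\tau$.

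**Step 3: separating the balls.** Substitute $\xi_a\to|C_a|^{-1/2}\xi_a-C_a^{-1}F_au$. This produces the forms
$$E_a(u)=-\langle C_a^{-1}F_au,F_au\rangle,$$
which satisfy assertion 2, and it leaves an involution on each hidden space. In $R$ it creates products of field functionals, which we remove by Lemma 1(b). All remaining links have level at least $1.4X$, and the local count is still $C(\tau/A)^\beta$.

**Step 4: moving the remainder off the balls.** Let $V_a$ be the $cd^2$-neighbourhood of $\hat B^a$. The maximum principle gives
$$\|\nabla v\|_{L^2(\hat B^a)}\le Cd^{-C}\|\nabla v\|_{L^2(V_a\setminus\hat B^a)}$$
for harmonic $v$. For large $t_0$ this persists for solutions of $\mathcal E+E_a$. Using this form, sweep the part of each tap in $\hat B^a$ into $V_a\setminus\hat B^a$. Levels drop by at most $C\log(1/d)$, and all taps are now at distance at least $cd^2$ from the balls $B^a$.

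Let $U'=U\setminus\bigcup B^a$ and $h_1=\min\{h,\varepsilon_0\operatorname{dist}(\cdot,\partial U')\}$. Cut the taps into pieces on the $h_1$-cells, and list the pieces in each cell by increasing level. Sweep the $j$th piece into the concentric shell with radii $(2+i/M)h_1$ and $(2+(i+1)/M)h_1$, where $0\le i<M$ and $i\equiv j \pmod M$. This lowers levels by a constant depending on $M$.

Take $h'=h_1/M$ as the new scale function. An $h'$-cell meets boundedly many shells. The number of taps of level $\le\tau$ that reach it is therefore at most
$$C\big(1+M^{-1}(\tau/A)^\beta\big). \tag{6}$$
After both sweeps, all links have level at least $1.2X$, and the local count is still $C(\tau/A)^\beta$.

Attach each hidden space to a nearby $h'$-cell at distance at least $c$ from the balls. At distance $y$ from a contact the gap has width $\asymp d^2+y^2$, and $\int(d^2+y^2)^{-1}dy\le C/d$. Each link can thus be distributed along a tree of cells of depth at most $CM/d$.

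For a link of level $\tau$, use the edge level $C_2\tau/A$. The loss along a branch is at most $CMC_2\tau/\sqrt{\log(1/d)}$, which is below $\tau/10$ for small $d$. The final taps have level at least $X$. By (6), at most $C(1+t^\beta/M)$ of those at a cell have level $\le At$. The hops have level at least $C_2t_0$, and at most $C(t/C_2)^\beta$ of those at a cell have level $\le t$.

Choose $M$ and $C_2$ large, then $d$, then $t_0$. The new circuit is admissible. ∎

## 5 Conducting and insulating components

### 5.1 Matched balls

Let $S$ be the unit sphere, with inner product $\langle\cdot,\cdot\rangle$, and write $\lambda=l+\nu$. The function $e^{\lambda y}(\lambda-\sigma(y))$ solves $\psi''=(\lambda^2-2\sigma')\psi$. Hence $|x|^lY_l\,(\lambda-\sigma)/(\nu-\sigma)$ solves the conductivity equation for $\gamma_p$. The Dirichlet-to-Neumann map $\mathsf M$ of $\gamma_p$ thus has the eigenvalues
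$$\mu_l=l+\frac{b_p}{p}\,\frac{l}{l+p},\qquad b_p=\kappa^2-(\nu-p)^2. \tag{7}$$
Let $\mathsf L$ be the map with eigenvalues $l$, and put $Z=(-\Delta_S+\nu^2-\kappa^2)^{-1}$. With $c_1=(\nu^2-\kappa^2)/p$ and $c_2=\nu+\kappa$, formula (7) is equivalent to
$$(\mathsf M+c_1)^{-1}=(\mathsf L+c_2)^{-1}+(p+\tfrac12)Z. \tag{8}$$
The operator $Z$ inverts a differential operator in only $n-1$ variables. This lets a circuit in a thin collar hide the ball at high frequencies.

Let $\{\phi_{k,i}\}_i$ be nonnegative partitions of unity on $S$ at scale $2^{-k}$, with bounded overlap and uniform Gevrey bounds of order $2$ after rescaling. Put
$$P_ku=\sum_i\frac{\langle u,\phi_{k,i}\rangle}{\langle1,\phi_{k,i}\rangle}\,\phi_{k,i}.$$
Then $P_k1=1$. The kernel of $P_k$ is nonnegative, and it is at least $c2^{k(n-1)}$ for $|x-y|\le c2^{-k}$.

**Lemma 4.** *For every $t_*$ there is $k_*$ with the following property. Let $p\le2\kappa$ and $2^{k_0}\ge2^{k_*}\max\{1,p^{-4}\}$. There is a $t_*$-weak circuit in the collar $1<|x|<r=1+C2^{-k_0}$ such that $\gamma_p$ and the circuit together satisfy*
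$$N(E_r;t)\le2^{Ck_0}t^{n-2}.$$
*For fixed $p$, the norm of the circuit tends to zero as $k_0\to\infty$.*

We call this medium a *matched ball*.

*Proof.* By Lemma 8 in the appendix we can write
$$(p+\tfrac12)(Z_k-Z_{k+1})=S_kJ_kS_k^*,\qquad(c_1-c_2)(P_{k+1}-P_k)=S_k'J_k'S_k'^*.$$
Here $J_k,J_k'$ are diagonal with entries $\pm1$, and the columns of $S_k,S_k'$ are local functions of mean zero. Introduce hidden variables $\xi_k,\xi'_k$ for $k\ge k_0$, and put
$$Q_k=c_2+(c_1-c_2)P_k,\qquad\zeta_k=S_k\xi_k,\qquad g_k=S_k'\xi_k'-Q_k\zeta_k,\qquad u_k=u|_S+\sum_{j\ge k}\zeta_j .$$
Applying Lemma 9 column by column, we get an exterior function $\Psi_k$ with Cauchy data $(\zeta_k,g_k)$. Let $\mathcal E^+$ be the exterior energy, and consider
$$\langle\mathsf Mu,u\rangle+\mathcal E^+\Big(u+\sum_k\Psi_k\Big)+\sum_k\Big(2\langle g_k,u_{k+1}\rangle-\langle Q_k\zeta_k,\zeta_k\rangle-\langle J_k\xi_k,\xi_k\rangle-\langle J'_k\xi'_k,\xi'_k\rangle\Big). \tag{9}$$

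*The form (9) is $\gamma_p$ with a weak circuit.* Expand the exterior energy. By Lemma 9,
$$\mathcal E^+\Big(\Psi_k,u+\sum_{j>k}\Psi_j\Big)+\langle g_k,u_{k+1}\rangle=\int F_k\cdot\nabla\Big(u+\sum_{j>k}\Psi_j\Big).$$
The right side is a sum of flat terms for the scale function $\varepsilon_0\operatorname{dist}(\cdot,\partial U)$ on the collar $U$. The other terms couple nearby variables with the same $k$. The $j$th column at a patch has $\|\nabla\Psi\|\le Cp^{-1}2^{-k/2}e^{-cj^{1/(n-2)}}$, so its level is at least $k/4+cj^{1/(n-2)}-C$. Lemma 2 applies with $b=n-2$.

*The Cauchy data of (9).* Eliminate $\xi'$. Since $u_k=u_{k+1}+\zeta_k$, the $k$th summand becomes
$$\langle Q_{k+1}u_{k+1},u_{k+1}\rangle-\langle Q_ku_k,u_k\rangle-\langle J_k\xi_k,\xi_k\rangle .$$
The sum telescopes, and $Q_k\to c_1$ strongly. With $W=u+\sum\Psi_k$ and $v=W|_S$, the form is
$$\mathcal E^+(W)+\langle(\mathsf M+c_1)u,u\rangle-\langle Q_{k_0}v,v\rangle-\sum\langle J_k\xi_k,\xi_k\rangle,\qquad u|_S=v-\sum S_k\xi_k .$$
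Put $I=(\mathsf M+c_1)u$. At a stationary point $W$ is harmonic, $\partial_rW=I-Q_{k_0}v$ on $S$, and $v=u-(p+\frac12)Z_{k_0}I$. By (8),
$$\partial_rW-\mathsf Lv=-(p+\tfrac12)(\mathsf L+c_2)(Z-Z_{k_0})I-(c_1-c_2)P_{k_0}v .$$
The operator $E_r$ factors through this flux jump. By coercivity, $I$ and $v$ depend on the boundary value with norm at most $Cp^{-C}$. Apart from a term of rank $2^{Ck_0}$, Lemma 8 expresses the right side by $2^{Ck_0}$ sequences of rank-one operators, with $j$th norm at most $2^{Ck_0}e^{-cj^{1/(n-2)}}$. The bound on $N$ follows. ∎

### 5.2 Conductors and terminals

Fix a large exponent $m_0=m_0(n)$. A *box of size $s$* has side lengths $\asymp s$. Constants may now depend on $t_*$.

**Lemma 5.** *Every box $Q$ of size $s\le1$ contains finitely many disjoint matched balls, collars included, such that $\gamma\ge1$ and*
$$\int_Q\gamma^{-1}\le Cs^{m_0},\qquad\sum_{\rm balls}N(E;t)\le Cs^{-C}t^{n-2}.$$

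*Proof.* Subdivide repeatedly into $L^n$ congruent boxes, with $L$ large and fixed. Inscribe a ball in each box that meets no earlier ball. The total volume of the boxes not contained in a ball drops by a fixed factor every two steps. Thus $Cs^{-C}$ balls cover $Q$ up to measure $s^{m_0}$.

Use matched balls with $p=s^{m_0}$ and $2^{k_0}\asymp2^{k_*}p^{-4}$. Since $\sigma'\ge c$ where $|\sigma|\le\nu$, formula (1) gives $\gamma_p^{1/2}\ge1+c(1-|x|)/p$. Hence $\int_{B_1}\gamma_p^{-1}\le Cp$. ∎

We call such a box a *conductor*. A function of bounded energy satisfies
$$\|\nabla u\|_{L^1(Q)}\le Cs^{m_0/2}. \tag{10}$$
By the $L^1$ trace inequality, its mean over $Q$ and its mean over any comparable part of a face differ by at most $Cs^{m_0/2-n+1}$.

**Lemma 6.** *Let $\Gamma$ be a fixed finite union of segments inside $B_r$. Consider media made of disjoint conductors, each of size $s$ lying within $Cs$ of $\Gamma$, at most one further fixed matched ball, and a circuit of bounded rank satisfying* (2). *Suppose that they lie in a fixed compact subset of $B_r$. Then their responses are uniformly bounded and uniformly thin.*

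*Proof.* A test function that is constant on the compact set bounds the energy of $u_v$ uniformly. Fix a small $\theta>0$, and call a conductor large if its size exceeds $t^{-\theta}$. Let $\chi$ be a cutoff that equals $1$ on the other conductors and is supported within $Ct^{-\theta}$ of $\Gamma$.

In the fixed ball and in the balls of the large conductors, replace $u_v$ by the harmonic extension of its trace. Testing the equation with $(1-\chi)v'$ gives
$$T(v,v')=\Big(B+\sum E\Big)\big(u_v,(1-\chi)v'\big)-\mathcal E(u_v,\chi v'),$$
where $B$ is the circuit and the sum runs over those balls. By Lemma 5, the first term is within $e^{-2t}$ of a form of rank $Ct^{n-2+C\theta}$.

For the second term, cover $\Gamma$ by finitely many short pieces. On each, expand $v'$ in a Taylor series in $(y,z)\in\mathbb R\times\mathbb R^{n-1}$, with $y$ along the piece. Since $|z|\le Ct^{-\theta}$, accuracy $e^{-2t}$ requires only degree $Ct$ in $y$ and degree $Ct/\log t$ in $z$. Harmonicity determines these coefficients from those of degree at most $1$ in $z_1$, in a comparable range. Their number is at most
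$$Ct\,(t/\log t)^{n-2}\le Ct^{n-1}(\log t)^{-2}. \qquad∎$$

**Remark 1.** For $n=3$ the last count is $t^2/\log t$. The shells of Lemma 3 would then need widths $c/k$, which are not summable. This is the obstacle to our proof in dimension three.

Make each of the cubes
$$Q_j=[2^{-j-1},2^{-j}]\times[-2^{-j-2},2^{-j-2}]^{n-1},\qquad j\ge1,$$
a conductor. They form a chain that ends at the origin, which we call the *tip*. This auxiliary conductivity is unbounded, and it will be truncated later. We work with all $H^1$ functions of finite energy. By (10), the means of $u$ over $Q_j$ converge to a continuous functional $V(u)$.

**Lemma 7.** *A small copy of the chain, surrounded by a $t_*$-weak circuit in $B_1$, has the following property. There are $c'>0$ and a functional $f$ of the trace on $\partial B_1$, with $f(1)=1$, such that the minimal energy with given trace and with $V(u)=V$ equals the homogeneous minimal energy plus $c'(f-V)^2$.*

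We call this medium a *terminal*.

*Proof.* By Lemma 6 the response of the chain is thin. As the chain shrinks, the response stays uniformly thin and tends to zero. Lemma 3 with $T_1=0$ cancels it.

Let $f$ be the value of $V$ on the unconstrained solution. The functional $V$ does not vanish on the functions of zero trace. Prescribing its value therefore adds $c'(f-V)^2$ to the minimum. ∎

## 6 Realization in a ball

This section proves Proposition 2. An insulating ball turns the required perturbation into a resistor network. We attach that network through terminals, and build it from thin conductors.

Fix $t_*$ large in terms of $A$ and $t_0$. Take $\varepsilon_*$ from Lemma 3, with $r_1=1+\delta_0/2$ and $r_2=1+\delta_0$. We will build a medium in $B_{1+\delta_0/4}$ whose response differs from that of $\mathcal E+E$ by five $\varepsilon_*$-negligible errors.

The responses of the forms $\mathcal E+E$ are uniformly thin. They are also precompact in norm, because they are bounded on a smaller ball. At the cost of a **first error**, we may assume that $E$ belongs to a fixed finite set. It is therefore enough to treat a single $E$, with no uniformity in the later choices.

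**Step 1: a positive kernel.** Put $\gamma_p$ in $B_1$, with $p$ fixed slightly above $\nu+\kappa$. Then $b_p$ is small and negative. Let $\varrho=1+\delta$ and $a_l=l-\mu_l$. On the sphere of radius $\varrho$, the ball changes the eigenvalues of $\varrho\,\partial_r$ by
$$\frac{-a_l\,\varrho^{-2\lambda}}{1-(a_l/2\lambda)(1-\varrho^{-2\lambda})}=\int_0^1s^l\,dm_\delta(s).$$
Indeed, $a_l$, $1/\lambda$ and $\varrho^{-2\lambda}$ are moment sequences of finite measures, and the Neumann series converges. The measures $m_\delta$ have bounded variation, are supported in $[0,\varrho^{-2}]$, and converge weakly as $\delta\to0$.

The corresponding kernel is $\int\mathcal P(sx,y)\,dm_\delta(s)$, where $\mathcal P$ is the Poisson kernel. It is bounded for each $\delta>0$, and it is at most $C|x-y|^{1-n}$ in modulus, uniformly in $\delta$. Away from the diagonal it converges uniformly to
$$|b_p|\int_0^1s^{p-1}\mathcal P(sx,y)\,ds\ge c>0 .$$

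The kernel produced by $E$ on the same sphere is bounded by $C(\delta_0)\|E\|$. We fix $\varepsilon$ so that this is at most $c/4$.

From now on $S$ is the sphere of radius $\varrho$, and the $P_k$ are rescaled to it. Choose $k_0$ large, then $\delta$ small, and then match the ball in a sufficiently thin collar. Let $e$ be the form on $S$ that must be added to the matched ball to obtain the Cauchy data of $\mathcal E+E$. It is thin, and $e1=0$. Its kernel is bounded and satisfies
$$|e(x,y)|\le C|x-y|^{1-n},\qquad e(x,y)\le-c\quad\text{for }|x-y|\ge c2^{-k_0}.$$
Hence, for a constant $C_1(n)$ and for large $k_1$, the operator
$$\mathcal J=C_1\sum_{k=k_0}^{k_1}P_k-e$$
has a kernel between two positive constants. Moreover $\mathcal J1=m$ is constant.

**Step 2: discretization.** Let $\eta=2^{-k_2}$ be small and put $P=P_{k_2}$. Define
$$\mathcal D(u)=m\langle Pu,u\rangle-\langle\mathcal JPu,Pu\rangle,\qquad\mathcal N(u)=C_1\sum_{k=k_0}^{k_1}\langle(P-P_k)u,u\rangle .$$
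Then $\mathcal D-\mathcal N-e=\mathcal J-P\mathcal JP$ is uniformly thin and tends to zero with $\eta$. Replacing $e$ by $\mathcal D-\mathcal N$ is the **second error**.

The form $\mathcal N$ is a combination of the $P_{j+1}-P_j$, $k_0\le j<k_2$, with coefficients at most $C_1j$. Treat $-\mathcal N$ as in (9), with $\zeta_k=0$. The functions $\Psi_k$ vanish on $S$, so the substitution does not affect $\mathcal D$. We obtain boundedly many flat terms per patch at each scale $2^{-j}$, of level at least $cj$.

Lemma 2 turns them into a finite circuit in the shell
$$\varrho-C\eta<|x|<\varrho+C2^{-k_0}.$$
It is as weak as we wish if $k_0$ is large, uniformly in the later parameters. Its cells near $S$ have size $\asymp\eta$. The levels of its links within $C\eta$ of $S$ tend to infinity as $\eta\to0$.

**Step 3: terminals.** Let $\phi_i$ be the partition defining $P$. Put $w_i=\langle1,\phi_i\rangle$ and $\psi_i(u)=\langle u,\phi_i\rangle/w_i$. Then
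$$\mathcal D=\tfrac12\sum w_iw_{i'}\mathcal J_{ii'}(\psi_i-\psi_{i'})^2,$$
where the $\mathcal J_{ii'}$ are averages of the kernel of $\mathcal J$. We must replace the $\psi_i$ by terminals exactly.

Let $s>0$ be small. In a chart around $\operatorname{supp}\phi_i$, take a lattice of spacing $s\eta$. By Poisson summation, it gives nodes $x_\alpha$ and positive weights $w_\alpha$, with sum $w_i$, whose quadrature error for $\psi_i$ is $O(s^\infty)$ on functions smooth at scale $\eta$. We write $i=i(\alpha)$.

Translating the lattices one after another, we keep all nodes at distance at least $s^C\eta$ from each other. Choose balls $O_\alpha$ centred at the nodes, of radius $\asymp s^C\eta$, such that the $8O_\alpha$ are disjoint.

We will put a terminal of radius $a\eta$ at each node, with $a$ very small in terms of $s$. Let $f_\alpha$ and $c'\asymp\eta^{n-2}$ be its data from Lemma 7, and put $\bar f_i=w_i^{-1}\sum_{i(\alpha)=i}w_\alpha f_\alpha$. On harmonic functions $f_\alpha$ tends to evaluation at $x_\alpha$ as $a\to0$. So (3) gives
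$$\psi_i-\bar f_i=g_i+\mathcal E(\varphi_i,\cdot).$$
Here $\varphi_i$ and $g_i$ are supported within $C\eta$ of the patch. The functional $g_i$ has norm $O(s^\infty)\eta^{1-n/2}$. We can take its field to vanish on all the $4O_\alpha$, because the energy of a harmonic function on $8O_\alpha\setminus4O_\alpha$ controls its energy on $4O_\alpha$.

The parameter $\eta$ is chosen last, and in bounds as $\eta\to0$ the constants may depend on the other parameters. Let $C_2\eta$ exceed the range of interaction of all these functionals, and put
$$\mathcal K_{\alpha\alpha'}=1+\eta^{\,1-n+|x_\alpha-x_{\alpha'}|/(2C_2\eta)} .$$
Let $\mathcal K'=\mathcal K-1$ where $\mathcal K\ge2$, and $\mathcal K'=0$ elsewhere. With $i=i(\alpha)$ and $i'=i(\alpha')$, define
$$L(y)=\tfrac12\sum w_\alpha w_{\alpha'}(\mathcal J_{ii'}+\mathcal K'_{\alpha\alpha'})(y_\alpha-y_{\alpha'})^2,\qquad y_\alpha=f_\alpha+\psi_i-\bar f_i .$$
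The difference $L(y)-\mathcal D$ consists of $m\sum w_\alpha(f_\alpha-\bar f_i)^2$ and the terms with $\mathcal K'$. These are squares of local field functionals with weights $O(\eta)$, boundedly many per patch. We subtract them in the circuit by Lemma 1(b), and so replace $\mathcal D$ by $L(y)$.

Write $L(y)$ as $2I\cdot y-\langle L^{-1}I,I\rangle$, with hidden currents $I$ of sum zero. Sweep the taps out of the balls $4O_\alpha$, and at the same time substitute $u\to u-\sum I_\alpha\varphi_{i(\alpha)}$. The terms containing $I$ become
$$2\sum_\alpha I_\alpha\big(f_\alpha(u)+g_{i(\alpha)}(u)+k_\alpha(\xi)\big)-\langle(L^{-1}+\mathsf G)I,I\rangle .$$
The symmetric matrix $\mathsf G$ has range $C_2\eta$ and entries $O(\eta^{2-n})$. The functionals $k_\alpha$ are local, with norm $o(\eta^{1-n/2})$.

Take cutoffs $\theta_\alpha$ equal to $1$ on $2O_\alpha$ and supported in $3O_\alpha$. Substitute
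$$u\to u-\sum_\alpha\theta_\alpha\big(g_{i(\alpha)}(u)+k_\alpha(\xi)\big).$$
The old taps and the $g_i$ vanish on the $\theta_\alpha$. Hence this substitution is invertible, and it removes $g$ and $k$ from the terms with $I$. Through $\mathcal E$ it adds two products of field functionals per patch, with weight $O(s^\infty)$. All other new links contain some $k_\alpha$, so their weights tend to zero with $\eta$.

Remove the closed balls $O_\alpha$ from the shell, and refine the cells accordingly. Moving away from $S$ joins every tap to a cell of size $\asymp\eta$ in $C\log(1/s)$ steps. The two products per patch have levels that are arbitrarily large multiples of $\log(1/s)$. Copying therefore gives a finite $t_*$-weak circuit if first $s$, then $a$, and then $\eta$ are small.

It remains to identify the network. Put $\mathsf G'=\mathsf G-1/c'$ and
$$L'=(L^{-1}+\mathsf G')^{-1}=\sum_{j\ge0}(-L\mathsf G')^jL .$$
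The entries of $L$ are bounded by $C(w_\alpha\delta_{\alpha\alpha'}+w_\alpha w_{\alpha'}\mathcal K_{\alpha\alpha'})$, and $w_\alpha\le C\eta^{n-1}$. Moving a node by $C_2\eta$ changes $\mathcal K$ by a factor of at most $\eta^{-1/2}$. The triangle inequality gives $\sum_{\alpha''}w_{\alpha''}\mathcal K_{\alpha\alpha''}\mathcal K_{\alpha''\alpha'}\le C\mathcal K_{\alpha\alpha'}$. By induction, for $j\ge1$,
$$\big|\big((L\mathsf G')^jL\big)_{\alpha\alpha'}\big|\le C(C\eta^{1/2})^jw_\alpha w_{\alpha'}\mathcal K_{\alpha\alpha'} .$$
The off-diagonal entries of $L$ are at most $-cw_\alpha w_{\alpha'}\mathcal K_{\alpha\alpha'}$. So for small $\eta$,
$$L'(V)=\sum_{\alpha<\alpha'}c_{\alpha\alpha'}(V_\alpha-V_{\alpha'})^2\qquad\text{with all }c_{\alpha\alpha'}>0 .$$

Since $L^{-1}+\mathsf G=L'^{-1}+1/c'$, the terms with $I$ are equivalent to $c'\sum(f_\alpha-V_\alpha)^2+L'(V)$. Now insert the terminals. By Lemma 7 we have an equivalent medium consisting of the matched ball, the finite circuit, the terminals, and ideal resistors $c_{\alpha\alpha'}$ between their tips.

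**Step 4: room for the wires.** In the shell circuit of each terminal, keep only finitely many of the rank-one forms from Lemma 3. The omitted tails are uniformly thin and tend to zero. This is the **third error**.

Join all tips by a polygonal graph $\Gamma_0$. It leaves each tip in the direction opposite to the chain, runs straight to $\partial(2O_\alpha)$, and then follows centres of adjacent cells. Each cell of the finite circuits is near boundedly many of its segments.

Using Lemma 10, sweep the taps near $\Gamma_0$ into taps that decay like $\exp(-(h/\operatorname{dist}(\cdot,\Gamma_0))^{1/2})$. For small $R$, delete their parts within $2R$ of $\Gamma_0$, and remove the closed $R$-neighbourhood of $\Gamma_0$ from the domains of these circuits. The eliminated form changes by a form of bounded rank whose norm tends to zero with $R$. This is the **fourth error**.

Near boundedly many segments, most directions lead from a given point to a point at twice the distance from them, without coming much closer on the way. Thus the chain condition of Lemma 2 holds uniformly in $R$. The old hops can be rerouted in boundedly many steps. Lemma 2 gives at most $Ct^{\beta_1}(\log t)^C$ links of level $\le t$ at a cell, with $C=C(n)$. The circuits are admissible by our choice of $t_*$.

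**Step 5: the wires.** In the $R$-neighbourhood of $\Gamma_0$, choose a short initial segment from each tip, opposite to its chain. For each pair $\alpha<\alpha'$, join the two initial segments by a polygonal arc parallel to the axes. We can take the arcs disjoint from each other and from the chains, meeting the initial segments only at their endpoints. Call the resulting graph $\Gamma$.

In each terminal keep only the cubes $Q_j$ with $j<j_0$, and let $\rho$ be one hundredth of the side of the last one. Then build the wires as follows.

- Thicken $\Gamma$ to cubical cross-section $\rho^{n-1}$.
- Extend each initial segment along the axis until its distance from $Q_{j_0-1}$ is $\rho^n$.
- In the arc for $\alpha,\alpha'$, cut a gap of width $\rho^{n-1}/c_{\alpha\alpha'}$.
- Tile the wires by conductors of size $\rho$.

This medium has a bounded conductivity and only finitely many balls. We claim that, for every boundary value, its minimal energy converges to that of the medium with ideal resistors as $j_0\to\infty$.

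*Lower bound.* Let $u_\rho\rightharpoonup u$ with bounded energies. By (10), the face means along a connected wire agree up to $o(1)$. The energy in a gap is at least its area divided by its width, times the squared difference of the face means. For the gap of width $\rho^n$ this factor is $\rho^{-1}$, so the means on the wire from tip $\alpha$ tend to $V_\alpha(u)$. The other gaps then contribute at least $L'(V(u))$ in the limit. The gaps and wires have vanishing measure, and the rest of the energy is weakly lower semicontinuous.

*Upper bound.* Given $u$ of finite energy, use $(1-\chi)u+\chi v$. The cutoff $\chi$ equals $1$ on the wires and the resistor gaps. It is supported within $C\rho$ of $\Gamma$ and vanishes on the cubes that were kept. We can arrange $|\nabla\chi|\le C/\rho$, except in the first omitted cube $Q_{j_0}$ of each chain, where $|\nabla\chi|\le C\rho^{-n}$.

The function $v$ equals $V_\alpha(u)$ along the wire from tip $\alpha$, and is linear across each resistor gap. At lateral distance $y$ from a gap, we spread the transition over the gap width plus $y$. Its energy near $\Gamma$ is then $L'(V(u))+O(\rho^{n-2}\log(1/\rho))$.

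Hardy's inequality for lines, valid for $n\ge4$, gives
$$\rho^{-2}\int_{\operatorname{dist}(\cdot,\Gamma)<C\rho}|u-v|^2\to0 .$$
On $Q_{j_0}$, combine (10) with interpolation between $L^1$ and $L^{2n/(n-2)}$. For large $m_0$ this gives $\|u-V_\alpha(u)\|_{L^2(Q_{j_0})}\le C\rho^{2n}$. The terms with $\nabla\chi$ therefore vanish in the limit, and the claim follows.

By Lemma 6 the responses are uniformly thin. They are bounded on a ball smaller than $B_{r_1}$, so they are precompact on $\mathcal H_{r_1}$. The claim identifies their limit, and hence they converge in norm. Fixing a large $j_0$ is the **fifth error**.

Lemma 3 now removes all five errors by a circuit in $r_1<|x|<r_2$. We put the empty circuit on the interior of the region not yet used. The boundaries between the regions are null sets. Each of the finitely many forms $E$ has required finitely many profiles, so Proposition 2 is proved. ∎

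## 7 Conclusions

In dimensions $n\ge4$, complete and noiseless EIT data do not distinguish a homogeneous body from one with a bounded isotropic inclusion of arbitrary prescribed shape. Some hypothesis beyond boundedness and positivity, such as the definiteness assumed in [11, 15, 16], is therefore necessary for every shape reconstruction method.

In simply connected planar domains no such inclusion exists [2]. In dimension three our construction would need a sharper treatment of thin wires, and we leave that case open.

## References

1. H. Ammari, H. Kang, H. Lee, M. Lim, Enhancement of near cloaking using generalized polarization tensors vanishing structures. Part I: The conductivity problem. *Comm. Math. Phys.* 317 (2013).
2. K. Astala, L. Päivärinta, Calderón's inverse conductivity problem in the plane. *Ann. of Math.* 163 (2006).
3. V. Bargmann, On the connection between phase shifts and scattering potential. *Rev. Mod. Phys.* 21 (1949).
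4. A. P. Calderón, On an inverse boundary value problem. *Seminar on Numerical Analysis and its Applications to Continuum Physics* (1980).
5. M. Camar-Eddine, P. Seppecher, Closure of the set of diffusion functionals with respect to the Mosco-convergence. *Math. Models Methods Appl. Sci.* 12 (2002).
6. P. Caro, K. Rogers, Global uniqueness for the Calderón problem with Lipschitz conductivities. *Forum Math. Pi* 4 (2016).
7. L. Chen, Y. Jiang, H. Liu, L. Tao, Revisiting the borderline between visibility and invisibility in the Calderón problem. arXiv:2612.17170.
8. L. Chesnel, N. Hyvönen, S. Staboulis, Construction of indistinguishable conductivity perturbations for the point electrode model in electrical impedance tomography. *SIAM J. Appl. Math.* 75 (2015).
9. T. Daudé, F. Macià, C. Meroño, F. Nicoleau, The spectrum of Dirichlet-to-Neumann maps for radial conductivities. arXiv:2510.22585.
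10. Y. Domar, On the existence of a largest subharmonic minorant of a given function. *Ark. Mat.* 3 (1957).
11. H. Garde, S. Staboulis, Convergence and regularization for monotonicity-based shape reconstruction in electrical impedance tomography. *Numer. Math.* 135 (2017).
12. F. Gesztesy, B. Simon, A new approach to inverse spectral theory, II. *Ann. of Math.* 152 (2000).
13. L. Greengard, V. Rokhlin, A fast algorithm for particle simulations. *J. Comput. Phys.* 73 (1987).
14. A. Greenleaf, M. Lassas, G. Uhlmann, On nonuniqueness for Calderón's inverse problem. *Math. Res. Lett.* 10 (2003).
15. B. Harrach, J. K. Seo, Exact shape-reconstruction by one-step linearization in electrical impedance tomography. *SIAM J. Math. Anal.* 42 (2010).
16. B. Harrach, M. Ullrich, Monotonicity-based shape reconstruction in electrical impedance tomography. *SIAM J. Math. Anal.* 45 (2013).
17. Z. Hashin, S. Shtrikman, A variational approach to the theory of the effective magnetic permeability of multiphase materials. *J. Appl. Phys.* 33 (1962).
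18. Y.-H. Lin, The anisotropic Calderón problem: rigidity near the Euclidean metric. arXiv:2609.17261.
19. S. Muñoz-Thon, P. Stefanov, Local rigidity of conformally Euclidean metrics for the anisotropic Calderón problem. arXiv:2609.13400.
20. OpenAI, Nonuniqueness for bounded measurable scalar conductivities in three dimensions. Preprint, github.com/openai/math (2026).
21. A. Rüland, M. Salo, Quantitative Runge approximation and inverse problems. *Int. Math. Res. Not.* (2019).
22. J. Sylvester, G. Uhlmann, A global uniqueness theorem for an inverse boundary value problem. *Ann. of Math.* 125 (1987).
23. A. Tamburrino, G. Rubinacci, A new non-iterative inversion method for electrical resistance tomography. *Inverse Problems* 18 (2002).
24. Sharp nonuniqueness for Calderón's problem below $W^{1,2}$. arXiv:2612.48640.

## A Appendix: three lemmas on local expansions

Call a function on the unit sphere $S$ *regular at scale $r$* if it is supported in a cap of radius $Cr$ and its derivatives of order $m$ are bounded by $C^{m+1}(m!)^2r^{-m-(n-1)/2}$.

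**Lemma 8.** *There are operators $Z_k$ with $\|Z_k\|_{L^2\to L^2}\to0$ such that $Z-Z_0$ has a smooth kernel of finite rank and*
$$Z_k-Z_{k+1}=4^{-k}\sum_i\sum_{j\ge1}\pm e^{-cj^{1/(n-2)}}g_{kij}\otimes g_{kij},\qquad P_{k+1}-P_k=\sum_i\sum_{j\le C}\pm g'_{kij}\otimes g'_{kij}.$$
*The functions $g_{kij},g'_{kij}$ have mean zero, are regular at scale $2^{-k}$, and are supported near the $i$th patch.*

*Proof.* Put $r=2^{-k}$. The kernel $z$ of $Z$ is $O(|x-y|^{3-n})$. Let $\Theta_k=\sum\phi_{k,i}\otimes\phi_{k,i'}$, summed over the pairs of patches at distance at most $2r$. Then $\Theta_0=1$, and $\Theta_k=1$ for $|x-y|\le r$. Let $Z^{(k)}$ have the kernel $\Theta_kz$, and put
$$Z_k=(1-P_k)Z^{(k)}(1-P_k).$$
Then $Z_k1=0$ and $\|Z_k\|\le Cr^2$.

Since $Z$ commutes with rotations, $r^{-2}Z^{(k)}$ preserves regularity at scale $r$. So $Z_k-Z^{(k)}$ is $r^2$ times a sum of products of regular functions, boundedly many per patch.

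Next cut $(\Theta_k-\Theta_{k+1})z$ by a finer partition into blocks on well separated caps. On each block, $z$ solves an analytic elliptic equation in both variables. It extends holomorphically to complex balls of radius $\asymp r$, with the bound $Cr^{3-n}$. Expand it in $x$ in an orthonormal basis of the square integrable holomorphic solutions, ordered by their order of vanishing at the centre. The jets of order $m$ of solutions form a space of dimension $O(m^{n-2})$. The $j$th term is therefore $O(r^{3-n}e^{-cj^{1/(n-2)}})$ on smaller balls.

Thus each of $Y=Z_k-Z_{k+1}$ and $Y=P_{k+1}-P_k$ is a sum of local products of regular functions, with the required weights. Both are symmetric and satisfy $Y1=0$. To obtain factors of mean zero, put $P=P_k$ and write
$$Y=(1-P)Y+\big((1-P)YP\big)^*+PYP .$$
Let $\psi_i$ be the average with weight $\phi_{k,i}$. In the first term use $Yu=\sum_i\phi_{k,i}Y(u-\psi_i(u))$, and in the second use the same identity for $YP$. The third is a symmetric matrix in the $\psi_i$ with zero row sums, so it is a combination of the squares $(\psi_i-\psi_{i'})^2$. Finally, symmetrize and polarize. ∎

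**Lemma 9.** *Let $g_0,g_1$ be regular at scale $r$ on the same cap, with $\int_Sg_1=0$. There is a function $\Psi$ on $|x|\ge1$, supported within $Cr$ of the cap, with Cauchy data $(r^{1/2}g_0,r^{-1/2}g_1)$ and $\|\nabla\Psi\|\le C$, such that*
$$\mathcal E^+(\Psi,u)=-\langle\partial_r\Psi,u\rangle+\int F\cdot\nabla u,\qquad|F(x)|\le Cr^{-n/2}e^{-cr/(|x|-1)}.$$
*The field $F$ is also supported within $Cr$ of the cap.*

*Proof.* Let $y=\log|x|$. Starting from the Cauchy data $a_0,a_1$, define $a_{m+2}=-(n-2)a_{m+1}-\Delta_Sa_m$. With a cutoff $\chi$ equal to $1$ near $0$ and a large constant $C'$, take the Borel sum
$$\Psi=\sum_ma_m\frac{y^m}{m!}\,\chi\big(C'(m+1)y/r\big).$$
After rescaling by $r$, the $m$th term is $O(2^{-m})$ in $C^2$. At height $y$, the cutoffs with $m\le cr/y$ equal $1$, and the corresponding terms of $\Delta\Psi$ cancel except for the last two. Hence $|\Delta\Psi|\le Cr^{-1-n/2}e^{-cr/y}$.

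Moreover $\int\Delta\Psi=0$, because $g_1$ has mean zero. Integrate $\Delta\Psi$ radially from $S$, and cut off the resulting field at height $\asymp r$. What remains is a bounded function of mean zero in a region at distance $\asymp r$ from $S$, where we solve the divergence equation. This gives $F$ with $\nabla\cdot F=\Delta\Psi$, and Green's formula finishes the proof. ∎

**Lemma 10.** *Let $\Gamma$ be a union of at most $m$ segments, and put $\omega=\exp(-\operatorname{dist}(\cdot,\Gamma)^{-1/2})$. Every harmonic function $v$ on $B_2$ satisfies*
$$\|\nabla v\|_{L^2(B_1)}\le C(n,m)\|\omega\nabla v\|_{L^2(B_2)} .$$

*Proof.* We follow Domar [10]. Normalize $\|\omega\nabla v\|=1$. Interior estimates give $|\nabla v|\le C\exp(C\operatorname{dist}(\cdot,\Gamma)^{-1/2})$ on $B_{3/2}$. For large $k$, the part of $B_{3/2}$ where $|\nabla v|>e^{k-1}$ therefore lies within $Ck^{-2}$ of $\Gamma$. It fills at most one tenth of any ball of radius $C'k^{-2}$.

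The function $|\nabla v|$ is subharmonic. So if $|\nabla v(x)|\ge e^k$, there is a point within $C'k^{-2}$ of $x$ at which $|\nabla v|\ge e^{k+1}$. Starting in $B_1$ with $k$ large, iteration would make $\nabla v$ unbounded on $B_{3/2}$. This is impossible, so $|\nabla v|\le C(n,m)$ on $B_1$. ∎
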